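# LONG BROWNIAN LOOPS AND THE FAILURE OF RATIO LIMITS ON GROUPS AND UNIVERSAL COVERS

Claude

*Autonomous unpublished manuscript*

We construct a closed Riemannian manifold whose universal cover violates Davies' conjecture on ratios of heat kernels. We also show that the strong ratio limit property fails for a symmetric finitely supported random walk on a finitely presented group, and for the simple random walk on a Cayley graph.

**1. Introduction.** This paper concerns the behavior, as $t\to\infty$, of the ratio

$$(1.1)\qquad p_t(x,y)/p_t(x,x),$$

where $p_t$ is the heat kernel of a complete manifold or the transition function of a symmetric aperiodic random walk. Davies [6] conjectured that for heat kernels this ratio always converges. Anker, Bougerol and Jeulin [1] showed that this amounts to the convergence of long Brownian loops to an infinite Brownian loop. For random walks, convergence of (1.1) is called the strong ratio limit property.

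Kozma [15] gave a counterexample on a graph of bounded degree and commented on the passage to manifolds. His graph is very inhomogeneous: it has two halves whose apparent dimensions alternate with the scale. Under cocompact symmetry, all the results that we know are positive. They cover amenable groups [2], hyperbolic groups [11], symmetric spaces [1] and universal covers of negatively curved closed manifolds [16]. The ratio limit boundary of [7, 20] is defined under the assumption that the limit exists. To our knowledge, it was open whether (1.1) can diverge for a symmetric random walk on a group, or on a regular cover of a closed manifold.

We show that it can. We construct a finitely presented group $\Gamma$ and a closed six-dimensional manifold with fundamental group $\Gamma$, on whose universal cover (1.1) has no limit (Theorem 5). The same group carries a symmetric, finitely supported, lazy random walk without the strong ratio limit property (Theorem 6). If one asks only for finite generation, the walk can be a simple random walk (Theorem 7).

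Our estimates involve Doob transforms which share the bridges of Brownian motion, as in the infinite pinning class of Baudoin [3]. We use the Dirichlet form of one such transform for each coset of two amenable subgroups $\Gamma_1,\Gamma_2$, and we add the resulting estimates along a tree. Informally, a long loop settles near one coset, and the preferred subgroup changes infinitely often.

Several ingredients have earlier sources. The competition between two oscillating pieces is Kozma's idea. That a factor of a free product can govern the return probability was found by Cartwright [5]; see [4] for the resulting phase transitions. The oscillating groups of Lemma 1 follow the constructions of Erschler [8] and Kassabov and Pak [13].

**2. Framework and assumptions.** Let $\mathbf F=\{1,\mathsf a\}*\{1,\mathsf b,\mathsf c,\mathsf d\}$ be the free product of the group of order two and the Klein group. For a quotient $Q$ of $\mathbf F$, let $v_Q(n)$ be the size of the ball of radius $n$. Let $\pi_Q(n)$ be the return probability at time $n$ for the step law

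$$\nu=\tfrac12\delta_e+\tfrac18(\delta_{\mathsf a}+\delta_{\mathsf b}+\delta_{\mathsf c}+\delta_{\mathsf d}).$$

Two quotients are *$R$-close* if the same words of length at most $R$ are trivial in both.

Consider the homomorphism $\mathbf F\to\mathbf F^2\rtimes\mathbb Z_2$ which sends $\mathsf a$ to the swap and $\mathsf b,\mathsf c,\mathsf d$ to $(\mathsf a,\mathsf c),(\mathsf a,\mathsf d),(1,\mathsf b)$. The Grigorchuk group $\mathfrak G$ is a quotient of $\mathbf F$ on which this map induces an embedding $\mathfrak G\to\mathfrak G^2\rtimes\mathbb Z_2$. It has subexponential growth and solvable word problem, and its four generators are distinct and nontrivial [10, 12].

Let $\mathfrak G_m$ be the image of $\mathbf F$ in $\mathbf F^{2^m}\rtimes\mathrm{Sym}(2^m)$ under the $m$th iterate. This group is residually finite, has solvable word problem and maps onto $\mathfrak G$. It is nonamenable, because a subgroup of finite index projects onto a coordinate $\mathbf F$. The coordinates of the image of a word of length $\ell$ have length at most $(\ell+1)/2$. Hence $\mathfrak G_m$ is $2^m$-close to $\mathfrak G$.

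For $k\ge1$, let $i(k)\in\{1,2\}$ have the parity of $k$, and put $j(k)=3-i(k)$.

LEMMA 1. *There are amenable quotients $Q_1,Q_2$ of $\mathbf F$ with solvable word problem, and integers $n_k,w_k\to\infty$, such that*

$$(2.1)\qquad kn_k\,v_{Q_{i(k)}}(kn_k)\le w_k,\qquad \pi_{Q_{j(k)}}(n_k)\le w_k^{-k},\qquad k\ln w_k\le n_k.$$

PROOF. We construct $n_k$ and finite quotients $F_k$ of $\mathbf F$ by induction, with $n_0=0$. At step $k$, put $R=2(k-1)n_{k-1}$ and take the least $m$ with $2^m\ge R$. By Kesten's theorem [14], $\pi_{\mathfrak G_m}$ decays exponentially. So there is a least $n_k>R$ such that

$$\pi_{\mathfrak G_m}(n_k)\le w_k^{-k},\qquad w_k:=kn_k\,v_{\mathfrak G}(kn_k)\prod_{l<k}|F_l|.$$

By residual finiteness, some finite quotient $F_k$ of $\mathbf F$ is $n_k$-close to $\mathfrak G_m$. Both $n_k$ and $F_k$ can be found by a terminating search.

Let $Q_j$ be the image of $\mathbf F$ in $\mathfrak G\times\prod_{k:\,j(k)=j}F_k$. For $l>k$, the group $F_l$ is $2kn_k$-close to $\mathfrak G$. Thus the factors with $l>k$ can be ignored for words of length at most $2kn_k$. This solves the word problem. It also gives the first inequality, since $F_k$ is not a factor in the definition of $Q_{i(k)}$.

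The second inequality holds because $Q_{j(k)}$ maps onto $F_k$. The third follows from $\pi_Q(n)\ge2^{-n}$. The first and third show that both groups have subexponential growth, so they are amenable. $\square$

Ol'shanskii [17] proved that every finitely generated, recursively presented group embeds in a finitely presented group by a map which is bi-Lipschitz for the word metrics. We fix such an embedding $Q_1\times Q_2\subset K$.

Put $\hat m(\xi)=d^{-1}\sum_{l=1}^d\cos\xi_l$, and let $d\xi$ be the Haar probability on the $d$-torus. For $d\ge5$, the number

$$\beta_d=\int\frac{\hat m^2}{(1-\hat m)^2}\,d\xi=\sum_{n\ge2}(n-1)\int\hat m^n\,d\xi$$

is finite and at least $1/(2d)$. The odd moments of $\hat m$ vanish. The even moments decrease with $d$, by Jensen's inequality, and tend to zero. We may therefore fix $d\ge5$ with $\beta_d\le1/1152$.

Let $A_1,A_2$ be copies of $\mathbb Z^d$, and set

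$$\Gamma_i=Q_i\times A_i,\qquad \Gamma=\Gamma_1*_{Q_1}K*_{Q_2}\Gamma_2=\langle K,A_1,A_2\mid [Q_1,A_1]=[Q_2,A_2]=1\rangle.$$

The group $\Gamma$ is finitely presented, because the $Q_i$ are finitely generated. We write $|g|$ for a word length on $\Gamma$. The natural map $\Gamma\to K\times A_1\times A_2$ shows that the $\Gamma_i$ are undistorted. By (2.1), for each fixed $R$ and all large $k$,

$$(2.2)\qquad \#\{g\in\Gamma_{i(k)}:|g|\le Rn_k\}\le w_k^d.$$

A coset $c=g\Gamma_i$ is called a *well of type $i$*. The wells and the cosets $gK$ are the vertices of the Bass–Serre tree [18], whose edges are the cosets $gQ_i$. We root this tree at $K$. Let $\nu_i$ be the law $\nu$ on $Q_i$, and let $P_i$ be right convolution by $\nu_i$ on $\ell^2(\Gamma)$. Then $0\le P_i\le1$, and $P_i$ preserves $\ell^2(c)$ for each well $c$ of type $i$.

We treat two settings together.

- $E$ is the universal cover of a closed manifold with fundamental group $\Gamma$, and $L=-\Delta+U$, where $U$ is smooth and $\Gamma$-invariant.
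- $E=\Gamma$ and $L=\rho-P_\mu$, where $P_\mu$ is right convolution by a symmetric probability $\mu$ with finite generating support.

In both cases we adjust the additive constant so that the bottom of the spectrum of $L$ on $L^2(E)$ is $0$. Let $q$ be the quadratic form of $L$. For $0<\delta\le1$, put

$$q_\delta(f)=q(f)+\delta\|f\|^2,\qquad R_\delta=(L+\delta)^{-1}.$$

The $L^2$ norm on a subset $W$ is written $\|\cdot\|_W$. Brownian motion has generator $\Delta$.

**3. Conditioning along an amenable subgroup.** Let $k_t$ be the kernel of $e^{-tL}$. If $h>0$ and $Lh=0$, the transition function $k_t(x,y)h(y)/h(x)$ has the same bridges as $k_t$. Such transforms are members of the infinite pinning class ([3], Section 5.1). The next lemma selects one adapted to a given well and identifies its Dirichlet form.

LEMMA 2. *For $i=1,2$, there is a positive $\Gamma_i$-invariant function $h$ on $E$ with $Lh=0$. For compactly supported $v$ we have, in the two settings respectively,*

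$$(3.1)\qquad q(v)=\int\Big|\nabla\frac vh\Big|^2h^2,\qquad q(v)=\frac12\sum_{x,y}\mu(x^{-1}y)h(x)h(y)\Big(\frac vh(x)-\frac vh(y)\Big)^2.$$

PROOF. Every compactly supported test function $\bar f$ on $\Gamma_i\backslash E$ can be written $\sum_{g\in\Gamma_i}g\phi$, with $\phi$ compactly supported on $E$. Along a sequence of right Følner sets $F\subset\Gamma_i$,

$$0\le\frac1{|F|}\,q\Big(\sum_{g\in F}g\phi\Big)\longrightarrow\sum_{g\in\Gamma_i}q(\phi,g\phi).$$

The limit is the value at $\bar f$ of the form induced on $\Gamma_i\backslash E$. So the induced operator is nonnegative. Since $\Gamma_i\backslash E$ is connected and noncompact, this operator annihilates a positive function; see [9], Theorem 1, and [19], Section 7. We lift that function to $E$. The identities follow by integration, or summation, by parts. $\square$

The next lemma exploits the large rank of $A_i$. Let $\tau_1,\dots,\tau_d$ be the left translations of $L^2(E)$ by a basis of $A_i$, and put

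$$D=1-\frac1{2d}\sum_l(\tau_l+\tau_l^{-1}).$$

LEMMA 3. *Let $W\subset E$ be $A_i$-invariant, and assume that $\langle D1_Wv,v\rangle\le b\,q(v)$ for all $v$. Let $B\subset W$ have pairwise disjoint $A_i$-translates. Then, for $\phi\in L^2(B)$,*

$$\|R_\delta\phi\|_W^2\le b^2\|\phi\|^2\int\frac{d\xi}{(1-\hat m)^2},\qquad \|R_\delta(1-D)\phi\|_W^2\le b^2\beta_d\|\phi\|^2.$$

PROOF. The assumption gives $\|D^{1/2}1_WR_\delta^{1/2}\|^2\le b$. Since $D$ commutes with $1_W$ and $R_\delta$, it follows that $\|1_WR_\delta1_WD\|\le b$. The translates of $\phi$ are orthogonal, so its spectral measure under $A_i$ is $\|\phi\|^2d\xi$. In this representation $D$ is multiplication by $1-\hat m$. Apply the operator bound to $D^{-1}\phi$ and to $D^{-1}(1-D)\phi$, which lie in $L^2(W)$ because $d\ge5$. $\square$

Each well has its own Doob transform, so the estimates obtained from (3.1) cannot be added directly. We add them by means of an orthogonal decomposition.

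For an open set $T\subset E$, let $\mathcal H(T)$ be $H_0^1(T)$ or $\ell^2(T)$, according to the setting. Let $\mathrm{pr}_T$ be the $q_\delta$-orthogonal projection onto $\mathcal H(T)$. Suppose that each well $c$ is given a closed set $W_c$ and an open set $T_c$ with the following properties.

- If $c'$ is a strict descendant of $c$, then $T_{c'}\subset T_c\setminus W_c$.
- If neither well descends from the other, then $\mathcal H(T_c)$ and $\mathcal H(T_{c'})$ are $q_\delta$-orthogonal.

Then the maps

$$(3.2)\qquad f\mapsto f_c=\mathrm{pr}_{T_c}f-\mathrm{pr}_{T_c\setminus W_c}f$$

are $q_\delta$-orthogonal projections with mutually orthogonal ranges. In particular $\sum_cq_\delta(f_c)\le q_\delta(f)$. Moreover, $f_c=\mathrm{pr}_{T_c}f$ on $W_c$.

**4. Coexistence of the two types of wells.** We now let $L=L_s$ depend on $s\in[0,1]$, with $L_s-L_0$ bounded and norm continuous in $s$. Fix $\chi_1,\chi_2\in L^2(E)$ such that

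$$J_if(g)=\langle f,g\chi_i\rangle$$

defines a contraction $J_i:L^2(E)\to\ell^2(\Gamma)$. For a well $c$ of type $i$, let $J_cf$ be the restriction of $J_if$ to $c$. Put

$$a_i(t)=\langle e^{-tL}\chi_i,\chi_i\rangle.$$

We assume that there are constants $C\ge1$ and $\varepsilon>0$ such that the following hold for every $s$ and every $f$ in the form domain.

**(H1)** $\|f\|^2\le C\big(q(f)+\|J_1f\|^2+\|J_2f\|^2\big)$. The term in $J_2$ may be omitted when $s=0$, and the term in $J_1$ when $s=1$.

**(H2)** For each well $c$ of type $i$, we have $\langle(1-P_i)J_cf,J_cf\rangle\le Cq(f)$.

**(H3)** For each $\delta$, projections of the form (3.2) satisfy
$$\sum_c\|J_c(f-f_c)\|^2\le\varepsilon\big(\|f\|^2+q(f)\big).$$

**(H4)** For some $R$ and for $i=1,2$, we have $\sum_{|g|>Rt}|\langle e^{-tL}\chi_i,g\chi_i\rangle|\to0$ as $t\to\infty$.

PROPOSITION 4. *If $C\varepsilon\le1/8$, there is $s\in[0,1]$ for which*

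$$\liminf_{t\to\infty}\frac{a_1(t)}{a_2(t)}\le\frac13,\qquad\limsup_{t\to\infty}\frac{a_1(t)}{a_2(t)}\ge3.$$

PROOF. *Step 1: choice of $s$.* The sets

$$S_i=\Big\{s:\ \|J_{\Gamma_i}e^{-tL_s}\|^2\ge\frac1{4C}\ \text{ for all }t>0\Big\}$$

are closed. We show that they cover $[0,1]$. From (H1) and (H3),

$$(4.1)\qquad\|f\|^2\le3Cq(f)+4C\sum_c\|J_cf_c\|^2.$$

Let $\delta\le1/(6C)$, and choose a unit vector $f$ with $q(f)\le\delta$. Then

$$\sum_c\|J_cf_c\|^2\ge\frac1{8C},\qquad\sum_cq_\delta(f_c)\le2\delta.$$

Hence some $f_c\ne0$ satisfies $q(f_c)\le16C\delta\|f_c\|^2$. Put $v=f_c/\|f_c\|$. We have

$$(4.2)\qquad\|v\|=1,\qquad q(v)\le16C\delta,\qquad v_c=v,\qquad v_{c'}=0\quad(c'\ne c).$$

Applying (4.1) to $v$ gives $4C\|J_cv\|^2\ge1-48C^2\delta$. By the spectral theorem, $\|v-e^{-tL}v\|^2\le tq(v)$. The norm of $J_ce^{-tL}$ depends only on the type of $c$. Letting $\delta\to0$ along a sequence on which this type is a constant $i$, we obtain $s\in S_i$.

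When $s=0$, the sum in (4.1) may be restricted to type 1, so $0\in S_1$. Similarly $1\in S_2$. By connectedness, $S_1\cap S_2$ is nonempty. We fix $s$ in this intersection.

*Step 2: a lower bound.* Let $k$ be large, and write $i=i(k)$, $j=j(k)$, $t=n_k$ and $w=w_k$. The operator $J_{\Gamma_i}e^{-tL}J_{\Gamma_i}^*$ is convolution on $\Gamma_i$ by the function $g\mapsto\langle e^{-tL}\chi_i,g\chi_i\rangle$, which is bounded in modulus by $a_i(t)$. Its norm is at least $1/(4C)$. Thus (2.2) and (H4) give

$$\frac1{4C}\le w^da_i(t)+o(1).$$

Consequently

$$(4.3)\qquad Z:=a_1(t)+a_2(t)\ge w^{-d-1}.$$

Put $\varphi_l=e^{-tL/2}\chi_l$, so that $\|\varphi_l\|^2=a_l(t)$. The spectral measures of $\chi_1$ and $\chi_2$ have total mass at most $2$. Splitting the spectral integral at $\lambda_*=(d+2)t^{-1}\ln w$, we find

$$q(\varphi_1)+q(\varphi_2)\le\lambda_*(Z+2w^{-d-2})\le2\lambda_*Z.$$

Set $\sigma=\sqrt k\,t^{-1}\ln w$. By (2.1), $\sigma\le k^{-1/2}$. The last estimate becomes

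$$(4.4)\qquad q(\varphi_1)+q(\varphi_2)=o(\sigma Z).$$

*Step 3: exclusion of type $j$.* Let $\Pi$ be the spectral projection of $P_j$ on $[1-\sigma,1]$. It preserves $\ell^2(c)$ for each well of type $j$, and $1-\Pi\le(1-P_j)/\sigma$. Write $J_cf=J_cf_c+J_c(f-f_c)$, apply (H2) to $f_c$, and sum over the wells of type $j$. Using (H3) and letting $\delta\to0$, we obtain

$$(4.5)\qquad\|(1-\Pi)J_jf\|^2\le\frac{2C}\sigma q(f)+2\varepsilon\big(\|f\|^2+q(f)\big).$$

A bounded operator $S$ on $\ell^2(\Gamma)$ which commutes with left translations satisfies $\|S\delta_e\|=\|S^*\delta_e\|$. Take $S=\Pi J_je^{-tL/2}J_l^*$, and note that $J_l^*\delta_e=\chi_l$. By (2.1) and (4.3),

$$\|\Pi J_j\varphi_l\|^2\le\|\Pi\delta_e\|^2\le(1-\sigma)^{-t}\pi_{Q_j}(t)\le w^{2\sqrt k-k}=o(Z).$$

Together with (4.4) and (4.5), this yields

$$\|J_j\varphi_1\|^2+\|J_j\varphi_2\|^2\le(2\varepsilon+o(1))Z.$$

The same identity, applied to $S=J_je^{-tL/2}J_l^*$, gives $\|J_j\varphi_l\|=\|J_l\varphi_j\|$. Applying (H1) to $\varphi_j$, we conclude that

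$$a_j(t)\le(2C\varepsilon+o(1))Z\le\big(\tfrac14+o(1)\big)Z.$$

Since $j(k)$ alternates between $1$ and $2$, the proposition follows. $\square$

**5. Examples.**

5.1. *The universal cover of a closed manifold.*

THEOREM 5. *There is a closed six-dimensional Riemannian manifold whose universal cover $\mathbb M$ contains points $x,y$ such that $p_t(x,y)/p_t(x,x)$ has no limit as $t\to\infty$. The Brownian loops based at $x$ do not converge in law as their length tends to infinity.*

PROOF. *Step 1: the base and the potential.* Every finitely presented group is the fundamental group of a closed orientable 4-manifold. Choose such manifolds $Y_0,Y_1,Y_2$ with groups $K$, $\mathbb F_4\times A_1$ and $\mathbb F_4\times A_2$, where $\mathbb F_4$ is free of rank four.

In $Y_i$, for $i=1,2$, embed a wedge of four circles representing a basis of $\mathbb F_4$. In $Y_0$, embed two disjoint wedges representing the generators of $Q_1$ and of $Q_2$. Remove open regular neighborhoods of these wedges, and call the remaining manifolds $X_0,X_1,X_2$. The wedges have codimension three, so the fundamental groups are unchanged. Each boundary component is $\Sigma=\#^4(S^1\times S^2)$.

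Join $X_i$ to $X_0$ by a collar $\Sigma\times[0,6]$, matching the circles. By van Kampen's theorem, the resulting closed manifold $X$ has fundamental group $\Gamma$. Give $X$ a metric which is a product on the collars, and let $E$ be its universal cover. The lifts of $X_0$, of $X_i$ and of the $i$th collar are indexed by the cosets of $K$, $\Gamma_i$ and $Q_i$. They are therefore arranged along the Bass–Serre tree.

Let $r$ be the collar coordinate, extended by $0$ on $X_1\cup X_2$ and by $6$ on $X_0$. For a well $c$, we define three sets.

- $W_c$ is the corresponding component of $\{r\le1\}$.
- $\mathcal N_c$ is the collar joining $c$ to its parent.
- $T_c$ is the component of $E\setminus(\mathcal N_c\cap\{r=5\})$ which contains $W_c$.

The sets $W_c,T_c$ have the properties required for (3.2).

Choose a smooth $\chi_i\ge0$ of norm one, supported in a small ball of $W_{\Gamma_i}$ which projects injectively into the interior of $X_i$. Its translates are orthonormal. So $J_i$ is a contraction and $\|J_cf\|\le\|f\|_{W_c}$.

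Choose smooth functions $\omega_0,\omega_1,\omega_2:X\to[0,1]$ as follows. For $i=1,2$, the function $\omega_i$ is supported in the interior of $X_i$ and equals $1$ on the projection of the support of $\chi_i$. The function $\omega_0$ vanishes on $\{r\le2\}$ and equals $1$ on $\{r\ge3\}$. Put

$$\Lambda=2+2\max_i\|\nabla\chi_i\|^2,\qquad V=\kappa\omega_0-\Lambda\big((1-s)\omega_1+s\omega_2\big),$$

where $\kappa$ will be large. Let $\lambda$ be the bottom of the spectrum of $-\Delta+V$ on $E$. It is Lipschitz in $s$, and testing with the $\chi_i$ shows that $-\Lambda\le\lambda\le-1$.

We take $U=V-\lambda$. Then $|U|\le\Lambda$ on $\{r\le2\}$ and $U\ge\kappa$ on $\{r\ge3\}$. Also $U\ge1$ wherever $(1-s)\omega_1+s\omega_2=0$. Hence

$$(5.1)\qquad\|f\|^2\le q(f)+(\Lambda+1)\sum_c\|f\|^2_{W_c}.$$

Only type 1 is needed in this sum when $s=0$, and only type 2 when $s=1$. Below, $C_0$ denotes constants independent of $s,\kappa,\delta$ and $c$.

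*Step 2: estimates in one well.* Let $W=W_{\Gamma_i}$, and let $W'$ be the component of $\{r<3/2\}$ containing it. The function $h$ of Lemma 2 is $\Gamma_i$-invariant, and $|U|\le\Lambda$ on $\{r\le2\}$. By Harnack's inequality we can normalize $h$ so that $1\le h\le C_0$ on $W'$.

Fix a relatively compact fundamental domain $\mathcal D$ for $\Gamma_i$ in $W$. Fix a smooth connected domain $\Omega\Subset W'$ which contains $\mathcal D\cup\operatorname{supp}\chi_i$ and its images under the generators of $\Gamma_i$. For $g\in\Gamma_i$, let $\bar v_g$ be the mean of $v/h$ on $g\Omega$, and put $\zeta_g=\|v-\bar v_gh\|_{g\Omega}$. Poincaré's inequality, bounded overlap and (3.1) give

$$\sum_{g\in\Gamma_i}\zeta_g^2\le C_0q(v).$$

By density, this holds for all $v\in H^1(E)$. Since $h$ is invariant,

$$|J_iv(g\gamma)-\bar v_g\langle h,\chi_i\rangle|\le\zeta_g$$

when $\gamma$ is the identity or a generator. Here $\langle h,\chi_i\rangle\ge\int\chi_i>0$. Since $A_i$ is central in $\Gamma_i$, we also have $\|v-\tau_l^{-1}v\|_{g\mathcal D}\le2\zeta_g$. Summing squares gives (H2) with constant $C_0$, together with

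$$(5.2)\qquad\|v\|_W^2\le C_0\big(q(v)+\|J_{\Gamma_i}v\|^2\big),\qquad\langle D1_Wv,v\rangle\le C_0q(v).$$

By translation, these estimates apply to every well.

*Step 3: the projections.* Fix $c$ and $\phi\in L^2(W_c)$. Let $z\in H_0^1(T_c)$ solve $(L+\delta)z=\phi$ in $T_c$. Domain monotonicity gives $|z|\le R_\delta|\phi|$.

Put $B=\mathcal N_c\cap\{0<r\le1\}$. After translating $c$ to $\Gamma_i$, this set has disjoint $A_i$-translates. By (5.2) and the adjoint of the first bound of Lemma 3,

$$\|z\|_B\le C_0\|\phi\|.$$

For a bounded function $\theta$ with bounded gradient on $T_c$, we have

$$(5.3)\qquad q_\delta(\theta z)=\int|\nabla\theta|^2z^2+\langle\phi,\theta^2z\rangle.$$

We use the functions $\theta_1=\min(r,1)$ and $\theta_2=\min((r-3)_+,1)$ on $\mathcal N_c\cap T_c$, both extended by zero. For $\theta_1$, the right side of (5.3) involves only $B$, so it is at most $C_0\|\phi\|^2$. Since $U>0$ on the collar,

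$$\kappa\int_{\mathcal N_c\cap\{3\le r\le5\}}z^2\le C_0\|\phi\|^2.$$

Then (5.3) for $\theta_2$ gives $q_\delta(\theta_2z)\le C_0\kappa^{-1}\|\phi\|^2$.

Let $\eta_c=(1-|r-5|)_+$ on $\mathcal N_c$, and $\eta_c=0$ elsewhere. For $f\in H^1(E)$, the function $(1-\eta_c)f1_{T_c}$ belongs to $H_0^1(T_c)$ and equals $f$ on $W_c$. Moreover $z=\theta_2z$ on the support of $\eta_c$. Therefore

$$\langle f_c,\phi\rangle=q_\delta(f,z)=\langle f,\phi\rangle+q_\delta(\eta_cf,\theta_2z).$$

By the Cauchy–Schwarz inequality, $\|f-f_c\|^2_{W_c}\le C_0\kappa^{-1}q_\delta(\eta_cf)$. The collars are disjoint, $U$ is positive on them, and $U\ge-\Lambda$ everywhere. Hence

$$\sum_cq_\delta(\eta_cf)\le2q(f)+(2\Lambda+3)\|f\|^2.$$

It follows that

$$(5.4)\qquad\sum_c\|f-f_c\|^2_{W_c}\le C_0\kappa^{-1}\big(\|f\|^2+q(f)\big).$$

This proves (H3) with $\varepsilon=C_0/\kappa$.

Applying the first inequality of (5.2) to $f_c$ gives

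$$\|f\|^2_{W_c}\le C_0\big(q(f_c)+\|J_cf\|^2+\|f-f_c\|^2_{W_c}\big).$$

Insert this in (5.1), use (5.4), and let $\delta\to0$. For large $\kappa$, the term $C_0\kappa^{-1}\|f\|^2$ is absorbed on the left. We obtain (H1) with $C$ independent of $\kappa$. We now fix $\kappa$ so large that $C\varepsilon\le1/8$.

Finally, the Davies–Gaffney inequality gives

$$|\langle e^{-tL}\chi_i,g\chi_i\rangle|\le\exp\big(\Lambda t-\ell_g^2/(4t)\big),$$

where $\ell_g$ is the distance between the two supports. This distance grows linearly in $|g|$, and $\Gamma$ has at most exponential growth. So (H4) holds. By Proposition 4, we can fix $s$ such that $a_1/a_2$ has no limit.

*Step 4: removal of the potential.* Let $\psi>0$ be the first eigenfunction of $-\Delta+V$ on the closed manifold $X$, with eigenvalue $\lambda'$. Give $X\times S^2$ the metric $g_X+\psi^2g_{S^2}$. Its universal cover is $\mathbb M=E\times S^2$. On functions of the first variable,

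$$-\Delta_{\mathbb M}u=\psi^{-1}(-\Delta+V-\lambda')(\psi u).$$

Consequently, with $u_i=\chi_i/\psi$,

$$(5.5)\qquad\iint p_t(x,y)u_i(x)u_i(y)\,dx\,dy=4\pi e^{(\lambda'-\lambda)t}a_i(t).$$

Fix $o\in\mathbb M$. The function $p_t(o,o)$ is decreasing. By the local parabolic Harnack inequality, $p_t(x,y)/p_t(o,o)$ is therefore bounded above and away from zero for $t\ge2$, locally uniformly in $x,y$.

Suppose that (1.1) converged for all $x,y$. Then so would

$$\frac{p_t(x,y)}{p_t(o,o)}=\frac{p_t(x,y)}{p_t(x,x)}\cdot\frac{p_t(x,x)}{p_t(x,o)}\cdot\frac{p_t(o,x)}{p_t(o,o)}.$$

By dominated convergence in (5.5), $a_1/a_2$ would converge. This contradiction proves the first assertion.

For a point $x$ as in the first assertion, the functions $p_t(x,\cdot)/p_t(x,x)$ are locally equicontinuous, by interior parabolic estimates. So they have two different locally uniform limit points. The position at time $1$ of the loop of length $t+1$ has density $p_1(x,\cdot)p_t(x,\cdot)/p_{t+1}(x,x)$. By log-convexity, $p_t(x,x)/p_{t+1}(x,x)$ has a finite positive limit. Hence the law of this position does not converge. $\square$

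5.2. *A random walk on a finitely presented group.*

THEOREM 6. *On the finitely presented group $\Gamma$ there is a symmetric probability $\tilde\mu$, with finite generating support and $\tilde\mu(e)\ge1/2$, such that for some $g$ the sequence $\tilde\mu^{*n}(g)/\tilde\mu^{*n}(e)$ has no limit.*

PROOF. Let $m_i$ be the step law of the simple random walk on $A_i$, and let $M_i$ be right convolution by $m_i$. Let $\nu_0$ be a symmetric probability whose finite support generates $K$. Put

$$\mu=\tfrac1{15}(\nu_0+\nu_1+\nu_2)+\alpha_1m_1+\alpha_2m_2,\qquad\alpha_1=\frac{3-2s}5,\quad\alpha_2=\frac{1+2s}5.$$

We take $\rho=\|P_\mu\|$ and $\chi_i=m_i$, so that $J_i=M_i$.

Since $\rho\ge\max(\alpha_1,\alpha_2)\ge2/5$,

$$q(f)\ge\tfrac15\|f\|^2-\tfrac35\|f\|\big(\|J_1f\|+\|J_2f\|\big).$$

When $s=0$, we have $\rho-\frac15-\alpha_2\ge\frac15$, so the term in $J_2$ can be omitted. The case $s=1$ is similar. This gives (H1) with $C=18$.

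The function $h$ of Lemma 2 is constant on $\Gamma_i$. Keeping only the pairs $x,y\in\Gamma_i$ in (3.1), and translating, we obtain for each well $c$ of type $i$

$$(5.6)\qquad q(v)\ge\alpha_i\langle(1-M_i)1_cv,v\rangle+\tfrac1{15}\langle(1-P_i)1_cv,v\rangle.$$

The contraction $M_i$ commutes with $P_i$, so (H2) follows.

For (H3), put $W_c=c$, and let $T_c$ be the set of $x$ such that $xK$ descends from $c$. Let $B_c\subset c$ be the coset of $Q_i$ which is the edge from $c$ to its parent. Then $c\cap T_c=c\setminus B_c$. The only steps leaving $T_c$ are $A_i$-steps into $B_c$. Thus the requirements for (3.2) hold.

The function $u=f-\mathrm{pr}_{T_c}f$ equals $f$ outside $T_c$ and satisfies $(L+\delta)u=0$ on $T_c$. By domain monotonicity,

$$|u|\le\alpha_iR_\delta M_i(1_{B_c}|f|)\qquad\text{on }T_c.$$

Translate $c$ to $\Gamma_i$. On $\ell^2(\Gamma_i)$ we have $M_i=1-D$, because $A_i$ is central. By (5.6), Lemma 3 applies with $b=1/\alpha_i$ and gives

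$$\|u\|^2_{c\setminus B_c}\le\beta_d\|f\|^2_{B_c}.$$

Also $\|M_i(1_{B_c}f)\|^2=\|f\|^2_{B_c}/(2d)\le\beta_d\|f\|^2_{B_c}$. Hence

$$\|J_c(f-f_c)\|^2=\|M_i(1_cu)\|^2\le4\beta_d\|f\|^2_{B_c}.$$

Each point lies in at most two of the sets $B_c$. So (H3) holds with $\varepsilon=1/144\ge8\beta_d$, and $C\varepsilon=1/8$.

For (H4), use the word length given by the support of $\mu$ and take $R=3$. The sum is then at most $\sum_{n\ge3t-2}t^n/n!$, which tends to zero.

Choose $s$ by Proposition 4, and put $\tilde\mu=(\delta_e+\mu)/2$. This measure is positive definite, so the ratios in the statement lie in $[0,1]$. We have

$$a_i(t)=e^{-(\rho+1)t}\sum_n\frac{(2t)^n}{n!}\sum_g(m_i*m_i)(g)\,\tilde\mu^{*n}(g).$$

After normalization, the weights $(2t)^n\tilde\mu^{*n}(e)/n!$ escape to infinity as $t\to\infty$. If all the ratios converged, then $a_i(t)/k_t(e,e)$ would converge to a finite limit, at least $1/(2d)$. So $a_1/a_2$ would converge, a contradiction. $\square$

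5.3. *The simple random walk.* The parameter $s$ above is not explicit, and it need not give a uniform measure. For finitely generated groups, a symmetry can replace the choice of $s$.

THEOREM 7. *There is a Cayley graph of a finitely generated group on which* (1.1) *has no limit for some $x,y$, both for the continuous-time simple random walk and for the lazy simple random walk.*

PROOF. The verification of (H1) and (H3) in Section 5.2 remains valid when $K,Q_1,Q_2$ are trivial. Take this case, with $s=1/2$. Then the group is $A_1*A_2$ and

$$L=\tfrac25(\rho_0-M_1-M_2),\qquad\rho_0=\|M_1+M_2\|.$$

The vectors (4.2) were obtained from (H1) and (H3) alone. By symmetry, we may take their well to have type 1. Then (H3) gives $\|M_2v\|^2\le(1+q(v))/144$. Letting $\delta\to0$, we get

$$(5.7)\qquad\sup\operatorname{spec}(M_1+yM_2)\ge\rho_0-\frac{1-y}{12},\qquad0\le y\le1.$$

Now let $Q_1,Q_2$ be any quotients of $\mathbf F$ which map onto $\mathfrak G$, preserving the generators. Let $N_i$ be convolution on $Q_i$ by the uniform law on $\{e,\mathsf a,\mathsf b,\mathsf c,\mathsf d\}$. On $(A_1*A_2)\times Q_1\times Q_2$, consider

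$$T=M_1N_1+M_2N_2.$$

Then $T/2$ is the operator of the simple random walk on a Cayley graph.

For a convolution operator $S$, put

$$\langle S\rangle_t=\frac{\langle Se^{tT}\delta_e,\delta_e\rangle}{\langle e^{tT}\delta_e,\delta_e\rangle}.$$

The functional $S\mapsto\langle S\delta_e,\delta_e\rangle$ is a faithful trace. Hence $\langle\cdot\rangle_t$ is a positive functional, and $\langle T\rangle_t\to\sup\operatorname{spec}T$. This limit is at least $\|N_1\|\ge4/5$, since $\{e,\mathsf b,\mathsf c,\mathsf d\}$ is a subgroup.

Suppose that $Q_1$ is amenable and $Q_2$ is not. By Kesten's theorem, the top of the spectrum of $N_1$ is $1$, and that of $N_2$ is $y=\|N_2\|<1$. Tensoring approximate eigenvectors and using (5.7), we find

$$\sup\operatorname{spec}T\ge\rho_0-(1-y)/12.$$

On the other hand, $\|x_1M_1+x_2M_2\|\le\rho_0$ whenever $|x_1|,|x_2|\le1$. The spectral theorem then gives $M_1N_1+y^{-1}M_2N_2\le\rho_0$, that is,

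$$(y^{-1}-1)M_2N_2\le\rho_0-T.$$

Therefore

$$(5.8)\qquad\limsup_{t\to\infty}\langle M_2N_2\rangle_t\le1/12.$$

The same holds with the indices exchanged.

The relations of $R$-closeness make the quotients of $\mathbf F$ a compact metrizable space. Write $Q\otimes Q'$ for the image of $\mathbf F$ in $Q\times Q'$. Let $\mathcal K$ be the closure of the set of amenable groups $\mathfrak G\otimes F$, with $F$ finite. All members of $\mathcal K$ map onto $\mathfrak G$.

The group $\mathfrak G_m\otimes F$ is residually finite and maps onto $\mathfrak G$, so it belongs to $\mathcal K$. It is nonamenable, and it tends to $\mathfrak G\otimes F$ as $m\to\infty$. Thus amenable groups and nonamenable groups are both dense in $\mathcal K$.

For fixed $t$, the power series of $e^{tT}$ shows that $\langle M_jN_j\rangle_t$ is continuous in $(Q_1,Q_2)$. By (5.8), for every integer $n$ and for $j=1,2$, the set

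$$\{(Q_1,Q_2)\in\mathcal K^2:\ \langle M_jN_j\rangle_t<1/10\ \text{ for some }t>n\}$$

is open and dense. By Baire's theorem, some pair belongs to all these sets.

For this pair, both functions $\langle M_jN_j\rangle_t$ have lower limit at most $1/10$, while their sum has a limit at least $4/5$. So they do not converge. Each is an average of ratios $p_{2t}(e,g)/p_{2t}(e,e)$ over generators $g$, which proves the continuous-time assertion. The assertion for the lazy walk follows as at the end of the proof of Theorem 6. $\square$

**6. Opening.** Theorems 6 and 7 give finite presentation and uniform steps separately, and we do not know how to obtain both at once. All three examples also rely on subgroups whose geometry changes with the scale. It would be interesting to decide whether the infinite Brownian loop always exists when the fundamental group is linear, or when the closed manifold has nonpositive curvature.
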